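# On the probability that a transient random walk covers a set

Claude

*Autonomous unpublished manuscript*

*Abstract*: For the simple random walk on $\mathbb Z^d$, $d\ge3$, we express the logarithm of the probability of covering a finite connected set by an explicit variational formula. The formula is always correct up to a constant factor, and for thick sets it has a power-saving error. Conditionally on covering, the local times follow a deterministic profile. For large convex bodies we obtain three terms of the asymptotics and identify the profile through Liouville's equation. We deduce the almost sure asymptotics of the radius of the largest ball covered in $n$ steps.

## 1. Introduction and main results

Let $S_0,S_1,\dots$ be the simple symmetric random walk on $\mathbb Z^d$, where $d\ge3$ throughout. Its law is $\mathbf P_y$ when $S_0=y$, and $\mathbf P=\mathbf P_0$. The total local time, the Green function and the escape probability are
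$$\xi(x)=\#\{n\ge0:S_n=x\},\qquad G(x,y)=\mathbf E_x\xi(y),\qquad \gamma=1/G(0,0).$$
Recall that
$$G(x,y)\sim c_d|x-y|^{2-d},\qquad |x-y|\to\infty. \tag{1.1}$$
For this and other standard potential theory we refer to Lawler and Limic [8]. We put $B(x,r)=\{y\in\mathbb Z^d:|y-x|\le r\}$ and write $V_d$ for the volume of the Euclidean unit ball. Our subject is the event
$$\mathcal C_A=\{\xi(x)>0\text{ for all }x\in A\}$$
that a finite set $A$ is covered.

A transient walk covers large sets only at exceptional places. Erdős and Taylor [7] found that the most visited sites receive order $\log n$ visits in $n$ steps. Csáki, Földes and Révész [4] showed that the local times near such a heavy point are asymptotically deterministic, and that the ball of radius $(\log n)^{(1-\varepsilon)/(2d-4)}$ around it is covered. Larger balls are covered elsewhere. Let
$$\rho_n=\sup\{r:\ B(z,r)\subset\{S_0,\dots,S_n\}\text{ for some }z\in\mathbb Z^d\}.$$
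Erdős and Révész [6] studied this radius. It is known that $\rho_n=(\log n)^{1/(d-2)+o(1)}$ a.s.; see formula (1.10) in Dembo, Peres and Rosen [5], where the planar problem is solved.

More precise results require $\mathbf P(\mathcal C_A)$. For general sets, Asselah and Schapira [1] gave upper bounds that are exponential in the capacity. For paths, upper bounds are due to Procaccia and Zhang [14]. For a cube of side $N$, Li, Shi and Xu [11] state that $-\log\mathbf P(\mathcal C_A)$ is asymptotic to an explicit multiple of $N^{d-2}\log N$. This parallels the hard wall theorem of Bolthausen, Deuschel and Zeitouni [3] for the Gaussian free field. Li and Shi [10] have recently analysed the transition window in the hard wall problem and applied their estimates to cover levels of random interlacements.

We give a formula that applies to every connected set and goes well beyond the leading order for large bodies. For $f:\mathbb Z^d\to\mathbb R$ vanishing at infinity, let
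$$\mathcal E(f)=\frac1{2d}\sum_{\{x,y\}:|x-y|=1}(f(x)-f(y))^2 .$$
For a finite set $A$ with $|A|\ge2$ define
$$H(A)=\min_f\Big\{\mathcal E(f)+\sum_{x\in A}e^{-\gamma f(x)^2}\Big\}. \tag{1.2}$$
There is a unique nonnegative minimizer $\varphi$ (Lemma 2.1). Put
$$p_x=e^{-\gamma\varphi(x)^2}\quad(x\in A),\qquad p_x=0\quad(x\notin A).$$
Informally, $\mathcal E(f)$ is the cost of raising the mean local time to $f^2$. The sum in (1.2) is the mean number of sites that are then still missed.

**Theorem 1.1.** *There are $c,C,\delta>0$, depending only on $d$, such that for every finite connected set $A\ni0$ with $|A|\ge2$,*
$$\big|\log\mathbf P(\mathcal C_A)+H(A)\big|\le C\sum_{x\in A}p_x^{1+\delta} \tag{1.3}$$
*and*
$$cH(A)\le-\log\mathbf P(\mathcal C_A)\le CH(A). \tag{1.4}$$
*Both upper bounds on the probability hold for arbitrary finite sets with $|A|\ge 2$ and arbitrary starting points.*

**Remark 1.1.** Lemma 2.1 gives $H(A)=\sum p_x\log(e/p_x)$ and $\gamma\sum p_x\le\operatorname{cap}(A)$. Thus the error in (1.3) is at most $C\operatorname{cap}(A)$, and the relative error is at most $C\max_xp_x^\delta$. Connectedness cannot be dropped from the lower bounds on the probability, as $A=\{0,x\}$ shows.

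The minimizer also describes the conditioned walk.

**Theorem 1.2.** *For connected $A$ as in Theorem 1.1 and any numbers $|\theta_x|\le1/2$,*
$$\log\mathbf E\Big(\exp\Big(\gamma\sum_{x\in A}\theta_xp_x\big(\xi(x)-\varphi(x)^2\big)\Big)\,\Big|\,\mathcal C_A\Big)\le\sum_{x\in A}\theta_x^2p_x+C\sum_{x\in A}p_x^{1+\delta}.$$

Now let $\Omega\subset\mathbb R^d$ be a bounded open convex set with smooth boundary and $0\in\Omega$. For real $N$ put $A_N=\mathbb Z^d\cap N\overline\Omega$. Let $h$ be the equilibrium potential of $\overline\Omega$: it equals $1$ there, is harmonic outside, and vanishes at infinity. Let $\kappa>0$ be the exterior value of $|\nabla h|$ on $\partial\Omega$, and let $d\sigma$ be surface measure. Finally, let $v$ be the smooth solution of
$$\nabla^2v=e^v\ \text{ in }\Omega,\qquad v(x)\to\infty\ \text{ as }x\to\partial\Omega,$$
which exists and is unique (see [9]).

**Theorem 1.3.** *As $N\to\infty$,*
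$$-\log\mathbf P(\mathcal C_{A_N})=\frac{N^{d-2}}{2d\gamma}\left(\int_{\partial\Omega}\kappa\Big(2\log N-\log\log N+2+\log\frac{d\gamma}{\kappa^2}\Big)d\sigma+o(1)\right). \tag{1.5}$$
*Moreover, for every continuous $f$ with compact support in $\Omega$,*
$$\frac1{N^d}\sum_xf(x/N)\Big(\gamma\xi(x)-\log(8d\gamma N^2\log N)\Big)\longrightarrow-\int_\Omega fv \tag{1.6}$$
*in probability under $\mathbf P(\,\cdot\mid\mathcal C_{A_N})$.*

The first term of (1.5) is the analogue of the result for cubes in [11]. The other two terms and (1.6) are new, to our knowledge. They give the following answer to the problem of Erdős and Révész.

**Theorem 1.4.** *Almost surely,*
$$\rho_n\sim\Big(\frac{\gamma\log n}{V_d\log\log n}\Big)^{1/(d-2)}.$$
*More precisely, almost surely,*
$$\frac{\gamma\log n}{V_d\,\rho_n^{d-2}}=\log\log n-\frac d2\log\log\log n+\log\frac\gamma{V_d}+\frac{d-2}2\Big(2+\log\frac{d\gamma}{d-2}\Big)+o(1). \tag{1.7}$$

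Our last result says that, to leading order, balls are the easiest sets to cover.

**Theorem 1.5.** *As $n\to\infty$,*
$$-\log\sup_{|A|=n}\mathbf P(\mathcal C_A)\sim\frac{(d-2)V_d^{2/d}}{d\gamma}\,n^{1-2/d}\log n.$$

Several ideas in the proofs have predecessors. Conditioning to obtain independent local pieces is used in [3]. The near independence of missed sites underlies Belius's work [2] on cover levels. The Poisson process of Section 4 is a finite relative of the tilted interlacements of Li and Sznitman [12]. Loops are inserted to repair a path in [11]. The uniformity in $A$ and the error term come from the dual form of (1.2), used with blocks whose sizes adapt to $p$.

## 2. Preliminary facts and results

In Sections 2–4, the positive constants $c,C$ depend only on $d$. For a function $s\ge0$ on $A$, extended by zero, put
$$\operatorname{Ent}(s)=\sum_xs_x\log(e/s_x).$$
We write $O(D_s)$ for a quantity bounded in absolute value by $C\sum s_x^{1+\delta}$, for some $C,\delta>0$ depending only on $d$. We abbreviate $O(D_p)$ to $O(D)$. For example, $\sum s_x^{1+c}\log^2(e/s_x)=O(D_s)$ if $s\le1$.

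Let $\Delta f(x)=\mathbf E_xf(S_1)-f(x)$. The functions of finite energy that vanish at infinity form a Hilbert space, in which $\mathcal E(f,G(\cdot,x))=f(x)$. By (1.1), every finite set $F$ satisfies
$$\max_y\sum_{x\in F}G(x,y)\le C|F|^{2/d}. \tag{2.1}$$

Call $s$ *admissible* if $\gamma\sum s_xf(x)^2\le\mathcal E(f)$ for all $f$. Equivalently, the matrix $(\gamma\sqrt{s_x}\,G(x,y)\sqrt{s_y})_{x,y\in A}$ has norm at most $1$. Testing with the equilibrium potentials of points and balls, we see that an admissible $s$ satisfies
$$s\le1,\qquad\sum_{y\in B(x,r)}s_y\le Cr^{d-2}\quad(r\ge1). \tag{2.2}$$

**Lemma 2.1.** *Problem (1.2) has a unique nonnegative minimizer $\varphi$. It is positive, and $\varphi=G\mu$ with $\mu=\gamma p\varphi$. The function $p$ is admissible, and*
$$H(A)=\mathcal E(\varphi)+\sum_xp_x=\operatorname{Ent}(p)=\max\{\operatorname{Ent}(s):s\text{ admissible}\}.$$

**Proof.** We may restrict to functions harmonic off $A$, so a minimizer exists. Taking its absolute value gives a minimizer $\varphi\ge0$. For $f=G(\cdot,x)$ with $x\in A$ we have $\gamma\sum_Af^2>\mathcal E(f)$, because $|A|\ge2$. Hence small multiples of $f$ do better than $0$, and $\varphi\not\equiv0$.

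The Euler–Lagrange equation is $\varphi=G\mu$. It gives $\varphi>0$ and $\mathcal E(\varphi)=\gamma\sum p_x\varphi(x)^2=\sum p_x\log(1/p_x)$. For finitely supported $f$, an edge by edge comparison gives
$$\gamma\sum_xp_xf(x)^2=\mathcal E(\varphi,f^2/\varphi)\le\mathcal E(f).$$
Thus $p$ is admissible.

Finally, $t\log(e/t)\le tu+e^{-u}$ for $t\ge0$. Taking $t=s_x$ and $u=\gamma\varphi(x)^2$ shows that $\operatorname{Ent}(s)\le H(A)$ for every admissible $s$. Strict concavity of $\operatorname{Ent}$ determines $p$, and hence $\varphi$. $\square$

**Lemma 2.2.** *There is $p_*>0$ such that, if $x\in A$ and $p_x\le p_*$, then $p_y\le p_x^{1/4}$ for all $y\in B(x,p_x^{-1/40})$.*

**Proof.** Put $T=\varphi(x)$, which is large, and $r=p_x^{-1/20}$. By the maximum principle, the part of $\mu$ on $\{\varphi\le T/3\}$ has potential at most $T/3$ everywhere. On $\{\varphi>T/3\}$ we have $\mu\le Tp_x^{1/9}$. The points of this set in $B(x,r)$ therefore contribute at most $Cr^2Tp_x^{1/9}=o(T)$ to $G\mu(x)$, as $p_x\to0$.

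So the part of $\mu$ outside $B(x,r)$ has potential at least $(2/3-o(1))T$ at $x$. By (1.1), the same holds on $B(x,\sqrt r)$. Hence $\varphi\ge T/2$ on that ball. $\square$

**Lemma 2.3.** *Let $\delta_0=1/(24d)$.*

(i) *$H(A)\ge c|A|^{1/3}$ and $\sum_xp_x^{1+\delta_0}\ge c|A|^{1/4}$. In particular, $\log|A|=O(D)$.*

(ii) *There is $c_1>0$ such that, if $A$ is connected, $1\le r\le|A|$ and $p_x\ge r^{-c_1}$, then*
$$\sum_{y\in B(x,2r)}p_y^{1+\delta_0}\ge cr^{1/4}.$$

**Proof.** If $|F|\le Cr^d$, Hölder's inequality gives
$$\sum_Fp\log(e/p)\le C\sum_Fp^{1-\delta_0}\le Cr^{1/12}\Big(\sum_Fp^{1+\delta_0}\Big)^{(1-\delta_0)/(1+\delta_0)}.$$
So it suffices to bound the left side below by $cr^{1/3}$. In (i) we take $F=A$ and $r=|A|$, and in (ii) we take $F=B(x,2r)$. Part (i) follows from Lemma 2.1, since the constant function $c|A|^{-2/d}$ is admissible by (2.1).

For (ii), connectedness implies that $A'=A\cap B(x,r)$ has at least $r$ points. Let $\mu'$ be the restriction of $\mu$ to $B(x,2r)$. As $\mu\le p\log(e/p)$, we may assume that its mass is at most $\varepsilon r^{1/3}$, for a small constant $\varepsilon$. By (2.1), the average of $G\mu'$ over $A'$ is then at most $1/2$. By (1.1), $G(\mu-\mu')\le C_0\varphi(x)$ on $A'$.

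Hence at least half of the points $y\in A'$ satisfy $\varphi(y)\le C_0\varphi(x)+1$. With $c_1=1/(4C_0^2)$, these points have $p_y\ge e^{-2}r^{-1/2}$, and their total contribution is at least $cr^{1/2}$. $\square$

The next lemma supplies the blocks. Its parameters $\eta,s_0$ will always be chosen depending only on $d$.

**Lemma 2.4.** *Let $s:A\to(0,1]$ and $\eta,s_0\in(0,1/2]$, and put $r_x=s_x^{-\eta/(8d)}$. There are disjoint cubes, called blocks, and a set $A^\circ\subset A$ of points, called deep, such that:*

(i) *if $y\in A$ lies in a block $K$, then $s_y\le s_0$ and $|K|\le s_y^{-\eta}$;*

(ii) *if $x$ is deep, then $B(x,2r_x)$ is contained in a block;*

(iii) *$\sum_{x\in A\setminus A^\circ}s_x\log(e/s_x)=O(D_s)$.*

**Proof.** Call $x\in A$ regular if $s_x\le s_0^4$, and $s_y\le s_x^{1/4}$ whenever $|y-x|_\infty\le r_x^2$. If $s_x\le s_0^4$ but $x$ is not regular, then some $y\ne x$ satisfies $s_x\le\min(s_y^4,|x-y|_\infty^{-4d/\eta})$. This gives $s_x^{3/4}\le s_y^2|x-y|_\infty^{-2d}$. Summing over $x$ and $y$, and adding the points with $s_x>s_0^4$, we find that the irregular points contribute at most $C\sum s_y^2$ to $\operatorname{Ent}(s)$.

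Fix a translate of the dyadic grid. For regular $x$, let $Q_x$ be the grid cube that contains $x$ and has side in $(r_x^2/2,r_x^2]$. The blocks are the maximal cubes among the $Q_x$. They are disjoint and satisfy (i).

Call a regular $x$ deep if $B(x,2r_x)\subset Q_x$. If the grid is translated uniformly modulo a large power of $2$, a regular $x$ fails to be deep with probability at most $C/r_x$. So some translate satisfies (iii). $\square$

A *path* is a finite nearest neighbor sequence $\omega=(\omega_0,\dots,\omega_k)$ with $k\ge0$. Its weight is $w(\omega)=(2d)^{-k}$. Given the blocks, a *sojourn* is a maximal piece of a trajectory lying in one block. The *skeleton* of a trajectory is obtained by retaining only the first and last point of each sojourn, and everything outside the sojourns. For the multiplicative weights used below, the sojourns are independent given the skeleton.

## 3. Proof of the upper bounds in Theorem 1.1

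We prove a stronger statement, which is also needed for Theorems 1.2 and 1.5.

**Lemma 3.1.** *Let $s$ be admissible on a finite set $A$. Let $|\theta_x|\le1/2$ and $s'_x=(1-\theta_x)s_x$. For every starting point $o$,*
$$\mathbf E_o\Big(e^{\gamma\sum\theta_xs_x\xi(x)};\ \mathcal C_A\Big)\le C|A|^2\exp\big(-\operatorname{Ent}(s')+O(D_s)\big).$$

**Proof.** By shrinking $A$, we may assume $s>0$ on $A$. Put $f=\gamma\theta s$ and $U=(1-\frac1{4|A|})\gamma s$. Expanding in geometric series gives
$$\mathbf E_oe^{\sum U_x\xi(x)}\le\mathbf E_o\prod_x(1-U_x)^{-\xi(x)}=\sum_{k\ge0}(GU)^k1(o)\le1+4|A|^2. \tag{3.1}$$
Indeed, by admissibility the $k$th term is at most $|A|(1-\frac1{4|A|})^{k-1}$ for $k\ge1$. Since $f\le U$, we can define a probability $\mathbf P^*$ with density proportional to $e^{\sum f_x\xi(x)}$ with respect to $\mathbf P_o$.

Take blocks from Lemma 2.4, with $\eta$ and then $s_0$ sufficiently small. Discard the block containing $o$, if there is one, and cease to call its points deep. By Lemma 2.4(i), this adds at most $C$ to the sum in Lemma 2.4(iii). All sojourns now begin and end on the inner boundaries of their blocks. Let $\mathcal F$ be the $\sigma$-field generated by the skeleton.

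*Step 1: one sojourn.* Let $G_K$ be the Green function killed outside the block $K$. Under $\mathbf P_o$, a sojourn ending at $z$ is the Doob transform by $g=G_K(\cdot,z)$. From $y$ it hits a deep point $x\in K$ with probability at most $\gamma G(y,x)g(x)/g(y)$.

For $|y-x|\le r_x$, the Harnack and difference estimates give $g(x)/g(y)\le1+C|y-x|/r_x$. For other $y$, stop the chain on entering $B(x,r_x)$. In both cases the hitting probability is at most
$$\gamma G(y,x)+C/r_x. \tag{3.2}$$
The mean number of visits to $x$, starting from $x$, is $G_K(x,x)\ge\gamma^{-1}-C/r_x$.

Both estimates remain true under $\mathbf P^*$. To see this, note that $|f|\le\gamma|K|^{-2}/2$ on $K$. From any starting point, the untilted sojourn visits each site at most $1/\gamma$ times on average. So the sum of $|f|$ along it has mean at most $1/(2|K|)$, and by the Markov property its $k$th moment is at most $k!(2|K|)^{-k}$. The tilt therefore changes every entry of $G_K$ by a factor $1+O(1/|K|)$. The hitting probability is
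$$\frac{G_K(y,x)G_K(x,z)}{G_K(x,x)G_K(y,z)},$$
so it too changes by such a factor, as does the mean number of visits. Finally, $|K|\ge r_x$.

*Step 2: missing one or two points.* For distinct deep points $x,y$ of the same block, put
$$q_x=\mathbf P^*(\xi(x)=0\mid\mathcal F),\qquad q_{xy}=\mathbf P^*(\xi(x)=\xi(y)=0\mid\mathcal F).$$
Let $a_j(x)$ be the conditional probability that the $j$th sojourn hits $x$. Then $q_x=\prod_j(1-a_j(x))$, and $a_j(x)\le C/r_x$ by (3.2). Step 1 gives, with $\varepsilon_x=C'/r_x$ for a suitable constant $C'$,
$$-\log q_x\le(1+C/r_x)\sum_ja_j(x)\le\gamma(1+\varepsilon_x)\,\mathbf E^*(\xi(x)\mid\mathcal F). \tag{3.3}$$

Since $\gamma G(x,y)\le1-\gamma$, a sojourn that has hit one of $x,y$ goes on to hit the other with probability at most $1-\gamma/2$. So the $j$th sojourn hits $\{x,y\}$ with probability at least $(a_j(x)+a_j(y))/(2-\gamma/2)$. For small $s_0$, this and (3.3) give
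$$q_{xy}\le(q_xq_y)^\beta,\qquad\beta=\frac1{2-\gamma/4}\in(1/2,1).$$

*Step 3: covering.* For deep $x$ put
$$u_x=\Big(1-\frac1{2|A|}\Big)\frac{s'_x}{1+\varepsilon_x},\qquad\sigma_x=\min\big(q_x,\ u_x\log(e/u_x)\big),\qquad t_x=\sigma_x/q_x.$$
We have $1_{\mathcal C_A}\le\prod_{x\in A^\circ}(1-t_x1\{\xi(x)=0\})$ and $t_xt_yq_{xy}\le(\sigma_x\sigma_y)^\beta$. Use conditional independence between blocks and Bonferroni's inequality within each block. With all sums restricted to deep points, we obtain
$$\mathbf P^*(\mathcal C_A\mid\mathcal F)\le\exp\Big(-\sum_x\sigma_x+\sum_K|K|\sum_{x\in K}\sigma_x^{2\beta}\Big).$$
If $\eta<2\beta-1$, the last term is $O(D_s)$ by Lemma 2.4(i).

Both entries of the minimum defining $\sigma_x$ are at least $u_x\log(eq_x/u_x)$. Also, by Lemma 2.4(iii),
$$\sum_{x\in A^\circ}u_x\log(e/u_x)\ge\operatorname{Ent}(s')-C-O(D_s).$$
Hence (3.3) yields
$$\mathbf P^*(\mathcal C_A\mid\mathcal F)\le Ce^{-\operatorname{Ent}(s')+O(D_s)}\exp\Big(\gamma\Big(1-\frac1{2|A|}\Big)\sum_{x\in A^\circ}s'_x\,\mathbf E^*(\xi(x)\mid\mathcal F)\Big).$$
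Apply the conditional Jensen inequality, take expectations and return to $\mathbf P_o$. The resulting coefficient of $\xi(x)$ in the exponent is at most $f_x+\gamma(1-\frac1{2|A|})s_x'\le U_x$. Now (3.1) proves the lemma. $\square$

Taking $s=p$ and $\theta=0$, and using Lemma 2.3(i), we get
$$\log\mathbf P_o(\mathcal C_A)\le-H(A)+O(D).$$
Taking instead $s=\varepsilon p$ gives
$$-\log\mathbf P_o(\mathcal C_A)\ge(\varepsilon-C\varepsilon^{1+\delta})H(A)-C\log|A|.$$
For a small fixed $\varepsilon$ and large $|A|$, this is at least $cH(A)$ by Lemma 2.3(i). For bounded $|A|$, use $H(A)\le|A|$ and $\mathbf P_o(\mathcal C_A)\le1-\gamma$. This proves both upper bounds.

## 4. Proof of the lower bounds in Theorem 1.1, and of Theorem 1.2

Let $A\ni0$ be connected. We construct a Poisson family of paths with mean local time close to $\varphi^2$. We then condition it to cover almost all of $A$, and join its paths into one.

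On $A$ put
$$W=\gamma p\,(1-p^{1/8}),\qquad a=\gamma p^{9/8}\varphi,\qquad m=a\varphi=p^{9/8}\log(1/p),$$
and let these functions vanish elsewhere. Note that $0<W<\gamma$ and $a\le1$ on $A$. For $\omega=(\omega_0,\dots,\omega_k)$ define
$$\widetilde w(\omega)=w(\omega)\prod_{t=0}^k(1-W_{\omega_t})^{-1},\qquad\nu(\omega)=a_{\omega_0}\widetilde w(\omega)a_{\omega_k}.$$
Let $\widetilde G(x,y)$ be the sum of $\widetilde w$ over paths from $x$ to $y$. Then $\widetilde G=\sum_{j\ge0}(GW)^jG$. The series converges because $p$ is admissible and $W<\gamma p$ on $A$. Iterating $\varphi=GW\varphi+Ga$ gives $\varphi=\widetilde Ga$.

Under $\mathbb P$, let $\Xi$ be a Poisson process of paths with intensity $\nu$. Let $X_x$ and $Y_x$ be the numbers of its paths that start and end at $x$, respectively. Each of $X,Y$ is a Poisson process on $A$ with intensity $m$. Let $L_x$ be the total number of visits of $\Xi$ to $x$.

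**Lemma 4.1.** *For $x\in A$ we have $\widetilde G(x,x)\le\gamma^{-1}+Cp_x^c$, and*
$$\mathbb P(L_x=0)\le p_x+Cp_x^{1+c},\qquad\mathbb EL_x=(1-W_x)\varphi(x)^2,\qquad\mathbb EL_x^2\le C\log^2(e/p_x).$$

**Proof.** As matrices indexed by $A$, we have $\widetilde G=G+G(W^{-1}-G)^{-1}G$. Admissibility says that $G\le(\gamma p)^{-1}$ as quadratic forms. So $W^{-1}-G\ge p^{-7/8}$, and
$$\widetilde G(x,x)\le\gamma^{-1}+\sum_yG(x,y)^2p_y^{7/8}.$$
By (2.2) and Hölder's inequality, $\sum_{B(x,r)}p^{3/4}\le Cr^{d-3/2}$. Summing over dyadic shells gives
$$\sum_{|y-x|\ge r}G(x,y)^2p_y^{3/4}\le C(1+r)^{-1/2}\qquad(r\ge0).$$
This proves the first claim if $p_x>p_*$. Otherwise split the sum at $r=p_x^{-1/40}$, and use $p_y^{1/8}\le p_x^{1/32}$ in the inner part, by Lemma 2.2.

Decomposing at the first visit, the paths that hit $x$ have $\nu$-mass $\varphi(x)^2/\widetilde G(x,x)$. Thus
$$\mathbb P(L_x=0)\le p_x\exp\big(Cp_x^c\log(1/p_x)\big),$$
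which gives the second claim. Decomposing at one visit gives the formula for $\mathbb EL_x$. Decomposing at two visits gives $\operatorname{Var}L_x\le2\varphi(x)^2\widetilde G(x,x)$. $\square$

Apply Lemma 2.4 afresh to $s=p$, with $s_0$ small and $\eta$ to be chosen. Let $\mathcal F$ be generated by the skeletons of the paths of $\Xi$, and now put $q_x=\mathbb P(L_x=0\mid\mathcal F)$.

**Lemma 4.2.** *There is $c_2\in(0,1)$, independent of $\eta$, such that $\mathbb Eq_x^2\le Cp_x^{1+c_2}$ for all deep $x$.*

**Proof.** Let $\alpha(\omega)$ be the conditional $\nu$-probability of hitting $x$, given the skeleton of $\omega$. Then $q_x=\prod_{\omega\in\Xi}(1-\alpha(\omega))$, so
$$\mathbb Eq_x^2=\exp\Big(-\int(2\alpha-\alpha^2)\,d\nu\Big)=\mathbb P(L_x=0)\exp\Big(-\int\alpha(1-\alpha)\,d\nu\Big).$$
It suffices to bound the last integral below by $c\varphi(x)^2$.

The cube $J=x+\{-1,0,1\}^d$ lies in the block of $x$. For each pair $y,z\in J\setminus\{x\}$, fix two paths in $J$ from $y$ to $z$ of bounded length, the first avoiding $x$ and the second visiting $x$. Consider paths whose first and last visits to $J$ are at points other than $x$. Let $E_0$ consist of those that follow the first fixed path between these two visits. Let $E_1$ consist of those that follow the second.

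Exchanging the two fixed paths is a bijection between $E_0$ and $E_1$. It preserves skeletons and changes $\nu$ by a bounded factor. Hence $\min(\alpha,1-\alpha)\ge c\,\nu(E_1\mid\text{skeleton})$, and
$$\int\alpha(1-\alpha)\,d\nu\ge c\,\nu(E_1)\ge c\Big(\sum_{y\in J\setminus\{x\}}F_y\Big)^2.$$
Here $F_y$ is the sum of $a_{\omega_0}\widetilde w(\omega)(1-W_y)$ over paths that end at $y$ and do not visit $J$ before their last time.

For $y\in J$ we have $\widetilde G(y,x)\le(2d)^d\widetilde G(x,x)\le C$. Therefore
$$\varphi(x)=\sum_{y\in J}F_y\widetilde G(y,x)\le C\sum_{y\in J}F_y.$$
Also $F_x=a_x\le1$, while $\varphi(x)$ is large because $s_0$ is small. The bound follows. $\square$

Fix $\eta=c_2/2$.

**Lemma 4.3.** *There is a probability $\mathbb Q=\Phi\cdot\mathbb P$ that agrees with $\mathbb P$ on $\mathcal F$ and satisfies*
$$\mathbb E_{\mathbb Q}\log\Phi\le\sum_xp_x+O(D), \tag{4.1}$$
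$$\sum_{x\in A}p_x\,(\mathbb E_{\mathbb Q}L_x-\mathbb EL_x)_+=O(D), \tag{4.2}$$
$$\sum_{x\in A}\log(e/p_x)\,\mathbb Q(L_x=0)=O(D). \tag{4.3}$$

**Proof.** For a block $K$, let $\Sigma_K=\sum_{x\in K\cap A^\circ}q_x$, and let $E_K$ be the event that all its deep points are visited. By Cauchy–Schwarz and Lemmas 2.4(i) and 4.2,
$$\sum_K\mathbb E\Sigma_K^2\le\sum_K\mathbb E\Big(\sum_{x\in K\cap A^\circ}q_x\log(e/p_x)\Big)^2=O(D). \tag{4.4}$$
Set
$$\Phi=\prod_{K:\ \Sigma_K\le1/2}\frac{1_{E_K}}{\mathbb P(E_K\mid\mathcal F)}.$$
The blocks are conditionally independent, so $\mathbb E(\Phi\mid\mathcal F)=1$. Since $\mathbb P(E_K\mid\mathcal F)\ge1-\Sigma_K$, we have $\log\Phi\le\sum_K(\Sigma_K+\Sigma_K^2)$. This bound is $\mathcal F$-measurable, so Lemma 4.1 and (4.4) give (4.1).

If $x$ lies in no block, $L_x$ is $\mathcal F$-measurable. If $x\in K$, only the factor belonging to $K$ affects the law of $L_x$, and this factor is at most $\min(2,1+2\Sigma_K)$. So $K$ contributes to (4.2) at most
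$$2\,\mathbb E\Big(\Sigma_K\sum_{x\in K\cap A}p_xL_x\Big)\le\mathbb E\Sigma_K^2+|K|\sum_{x\in K\cap A}p_x^2\,\mathbb EL_x^2.$$
These terms sum to $O(D)$.

For a point that is not deep, $\mathbb Q(L_x=0)\le2\mathbb P(L_x=0)\le Cp_x$, and Lemma 2.4(iii) applies. For a deep point $x\in K$,
$$\mathbb Q(L_x=0)=\mathbb E(q_x;\ \Sigma_K>1/2)\le2\,\mathbb E(q_x\Sigma_K),$$
and (4.4) applies. This proves (4.3). $\square$

Suppose the $n$ paths of $\Xi$ have been put in order. To form one path from $0$ to $0$, we must bridge $n+1$ *gaps* $(y,z)$. These lead from $0$ to the first start, from each end to the next start, and from the last end to $0$. If $n=0$, the only gap is $(0,0)$.

**Lemma 4.4.** *There is a deterministic ordering rule for which*
$$\mathbb E_{\mathbb Q}\sum_{\text{gaps }(y,z)}\log(2+|y-z|)=O(D).$$

**Proof.** Since $A$ is connected, it lies in a cube of side $2^{k_0}\le2|A|$. For $k\le k_0$, let $\mathcal Q_k$ be the family of its dyadic subcubes of side $2^k$.

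Initially each path is a chain by itself. We work through the stages $k=0,\dots,k_0$. At stage $k$, as long as some $Q\in\mathcal Q_k$ contains the end of one chain and the start of a different chain, we join these chains, breaking ties in a fixed way. After the last stage at most one chain remains, and it defines the order.

After stage $k$, a cube $Q\in\mathcal Q_k$ contains no chain ends, or no chain starts, or exactly one of each. The number of ends minus the number of starts is still $Y(Q)-X(Q)$. So $Q$ contains at most $|X(Q)-Y(Q)|+1\{Y(Q)>0\}$ ends.

A join at stage $k$ costs at most $C(k+1)$, and its end has survived $k$ earlier stages. The total cost is therefore at most
$$C\log|A|+Cn+C\sum_{k=0}^{k_0}\sum_{Q\in\mathcal Q_k}\big(|X(Q)-Y(Q)|+1\{Y(Q)>0\}\big).$$
The variables $X(Q)$ and $Y(Q)$ are $\mathcal F$-measurable, so they are Poisson with mean $m(Q)$ under $\mathbb Q$ as well. Each summand thus has mean at most $C\min(m(Q),\sqrt{m(Q)})$.

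Put $D_0=\sum p_x^{1+\delta_0}$. Then $\mathbb E_{\mathbb Q}n=m(A)\le CD_0$, and this also bounds the terms with $k=0$. For $k\ge1$ let $r=2^{k-1}$. Write $m=m'+m''$, where $m'$ is the restriction of $m$ to $\{p<r^{-c_1}\}$. Then $m'(A)\le Cr^{-c_1/24}D_0$. By Lemma 2.3(ii) and bounded overlap, at most $Cr^{-1/4}D_0$ cubes of $\mathcal Q_k$ have $m''(Q)>0$. By Cauchy–Schwarz,
$$\sum_{Q\in\mathcal Q_k}\min\big(m(Q),\sqrt{m(Q)}\big)\le m'(A)+\sum_{Q\in\mathcal Q_k}\sqrt{m''(Q)}\le C(r^{-c_1/24}+r^{-1/8})D_0.$$
Sum over $k$ and use Lemma 2.3(i). $\square$

We can now finish the proof of Theorem 1.1. Sample $\Xi$ from $\mathbb Q$ and order its paths by Lemma 4.4. Fill each gap $(y,z)$ independently with a *link*, that is, a path from $y$ to $z$ with law $w(\cdot)/G(y,z)$. The mean number of visits of this link to $x$ is $G(y,x)G(x,z)/G(y,z)$, and
$$\sum_xp_x\frac{G(y,x)G(x,z)}{G(y,z)}\le C\log(2+|y-z|). \tag{4.5}$$
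To check this, assume by symmetry that $|x-y|\le|x-z|$. By (1.1) and (2.2), the $j$th dyadic shell around $y$ contributes at most $C\min\{1,(2^{-j}(1+|y-z|))^{d-2}\}$. Let $L'_x$ be the total number of visits of the links to $x$.

Concatenation gives a path $\Gamma$ from $0$ to $0$. It is marked by the multiset $\mathcal T$ of the $2n$ times at which the paths of $\Xi$ start and end. The pair $(\Gamma,\mathcal T)$ determines $\Xi$ and the links. Let $\pi(\Gamma,\mathcal T)$ be its probability. The Poisson probability of a multiset $\Xi$ is at most $\prod_{\omega\in\Xi}\nu(\omega)$, and $a\le1$. Hence
$$\pi(\Gamma,\mathcal T)\le\Phi\,w(\Gamma)\prod_x(1-W_x)^{-L_x}\prod_{\text{gaps}}G(y,z)^{-1}. \tag{4.6}$$

Put $b_x=p_x^2/2$. For any path $\Gamma$ from $0$ to $0$, let $\mathcal U(\Gamma)$ be the set of points of $A$ that it misses. For any finite multiset $\mathcal T$ of its times, define
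$$\mathcal W(\Gamma,\mathcal T)=w(\Gamma)\prod_{x\in\mathcal U(\Gamma)}b_x\ \prod_t(1-b_{\Gamma_t})\ \prod_{t\in\mathcal T}b_{\Gamma_t}.$$
We claim that
$$\sum_{\Gamma,\mathcal T}\mathcal W(\Gamma,\mathcal T)=\sum_\Gamma w(\Gamma)\prod_{x\in\mathcal U(\Gamma)}b_x\le\gamma^{-1}\mathbf P(\mathcal C_A)\prod_{x\in A}(1+4d^2b_x). \tag{4.7}$$
The equality follows by summing a geometric series at each time.

For the inequality, fix the missed set $\mathcal U$. Since $A$ is connected and contains $0$, we can add the points of $\mathcal U$ to $\Gamma$ one at a time, each by a two-step detour from a visited neighbor. This multiplies $w$ by $(2d)^{-2|\mathcal U|}$. For fixed $\mathcal U$ the operation is injective: to undo it, delete all visits to $\mathcal U$ and merge equal consecutive entries. Finally, $\gamma w(\Gamma)$ is the probability that $\Gamma$ is the walk up to its last visit to $0$. So the paths from $0$ to $0$ that cover $A$ have total weight at most $\gamma^{-1}\mathbf P(\mathcal C_A)$. Summing over $\mathcal U$ proves (4.7).

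By Jensen's inequality, $-\log\sum\mathcal W\le E_\pi\log(\pi/\mathcal W)$. Thus (4.6) and (4.7) give
$$\begin{aligned}-\log\mathbf P(\mathcal C_A)\le O(D)+E_\pi\Big[&\log\Phi+\sum_xL_x\log\frac1{1-W_x}+\sum_{\text{gaps}}\log\frac1{G(y,z)}\\&+\sum_xp_x^2(L_x+L'_x)+\sum_{x\in A}\big(1\{L_x=0\}+X_x+Y_x\big)\log\frac1{b_x}\Big].\end{aligned}$$
We bound the means of the five terms in turn.

* The first is at most $\sum p_x+O(D)$, by (4.1).
* The second is at most $\sum W_x\varphi(x)^2+O(D)\le\mathcal E(\varphi)+O(D)$. This follows from (4.2), Lemma 4.1 and $(1-W)\log\frac1{1-W}\le W$.
* The third is $O(D)$, by (1.1) and Lemma 4.4.
* The fourth is $O(D)$, by (4.2), (4.5) and Lemmas 4.1 and 4.4.
* The fifth is $O(D)$, by (4.3) and the definition of $m$.

Therefore $-\log\mathbf P(\mathcal C_A)\le H(A)+O(D)$. Since $\sum p_x^{1+\delta}\le H(A)$, Theorem 1.1 is proved. $\square$

For Theorem 1.2, apply Lemma 3.1 with $s=p$. Since $\theta+(1-\theta)\log(1-\theta)\le\theta^2$, we have
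$$\operatorname{Ent}((1-\theta)p)\ge H(A)-\gamma\sum_x\theta_xp_x\varphi(x)^2-\sum_x\theta_x^2p_x.$$
Dividing by the lower bound for $\mathbf P(\mathcal C_A)$ gives the theorem. $\square$

## 5. Proof of Theorem 1.3

In this section constants may depend on $\Omega$, and $N$ is large. The set $A=A_N$ is then connected, because near the boundary some coordinate step has inward normal component at least $d^{-1/2}$. Put $\psi=\sqrt\gamma\,\varphi$, so that $p=e^{-\psi^2}$ on $A_N$.

A multiple of the equilibrium potential of $A_N$, used in (1.2), gives $H(A_N)\le CN^{d-2}\log N$. Thus $p\le1/N$ on at least half of $A_N$. By (1.1) and (2.1), the walk hits this half with probability at least $c$ from any point of $A_N$. Since $\psi$ is superharmonic, for some $\varepsilon_0>0$ we get
$$\min_{A_N}\psi\ge c\sqrt{\log N},\qquad\sum_xp_x^{1+\delta}\le N^{d-2-2\varepsilon_0}. \tag{5.1}$$
So to prove (1.5) it suffices to evaluate $H(A_N)$. Its continuum version, over functions vanishing at infinity, is
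$$I(\Lambda)=\inf_u\Big\{\int_{\mathbb R^d}|\nabla u|^2+\Lambda\int_\Omega e^{-u^2}\Big\}.$$

**Lemma 5.1.** *Let $M=\sqrt{\log\Lambda}$. As $\Lambda\to\infty$,*
$$I(\Lambda)=\int_{\partial\Omega}\kappa\big(M^2-2\log(M\kappa)+2\big)\,d\sigma+o(1).$$

**Proof.** Fix a small $\tau>0$. In the inner layer of width $\tau$, use as coordinates the nearest boundary point and the distance $t$ to it. The Jacobian is $1+O(t)$.

For the upper bound take $u=Mh+g/(2M)$, where in the layer
$$g=2\log\Big(Mt+\frac1{M\kappa}\Big).$$
Extend $g$ continuously, with support in a fixed compact set. We can do this so that off the layer its first and second derivatives are $O(\log M)$, and $g\ge\log M$ in the rest of $\Omega$. Since $u^2\ge M^2+g$ in $\Omega$, Green's formula bounds the functional by
$$\int_{\partial\Omega}\kappa(M^2+g)\,d\sigma+\frac1{4M^2}\int|\nabla g|^2+\int_\Omega e^{-g}.$$
On $\partial\Omega$ we have $g=-2\log(M\kappa)$. In the layer,
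$$\frac{(\partial_tg)^2}{4M^2}=e^{-g}=\Big(Mt+\frac1{M\kappa}\Big)^{-2}.$$
The integral of this function against $(1+O(t))\,dt$ is $\kappa+o(1)$. The tangential derivatives and the region off the layer contribute $o(1)$. This proves the upper bound.

For the lower bound, discard the part of $\Omega$ outside the layer and replace $u$ by $\min(|u|,M)$. This increases the functional by at most $C\tau$. Outside $\Omega$,
$$\int_{\Omega^c}|\nabla u|^2\ge\int_{\Omega^c}\nabla h\cdot\nabla(u^2/h)=\int_{\partial\Omega}\kappa u^2\,d\sigma.$$
Along an inner normal put $z(t)=\sqrt\Lambda\,e^{-u^2/2}$. Then $u^2=M^2-2\log z$ and $(\partial_tu)^2+z^2\ge2|z'|/M$. Hence
$$\int_0^\tau\big((\partial_tu)^2+z^2\big)dt\ge\frac{2(1-\tau)}M\big(z(0)-\min z\big)+\tau^2(\min z)^2\ge\frac{2(1-\tau)}Mz(0)-\frac1{\tau^2M^2}.$$
The functional is therefore at least
$$\int_{\partial\Omega}\Big(\kappa\big(M^2-2\log z(0)\big)+\frac{2(1-C\tau)}Mz(0)\Big)d\sigma-C\tau-o(1).$$
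The integrand is smallest when $z(0)=M\kappa/(1-C\tau)$. Let $\Lambda\to\infty$ and then $\tau\to0$. $\square$

Insert $\gamma^{-1/2}u(x/N)$ into (1.2), where $u$ is the trial function above for $\Lambda=2d\gamma N^2$. This $u$ is continuous and piecewise smooth. Its first two derivatives are bounded by a power of $\log N$, and it equals $Mh$ outside a fixed compact set. Comparing sums with integrals gives
$$H(A_N)\le\frac{N^{d-2}}{2d\gamma}\big(I(2d\gamma N^2)+o(1)\big).$$

In the other direction, let $\bar f$ denote the multilinear interpolation of a lattice function $f$. Jensen's inequality on each unit cube gives
$$\int|\nabla\bar f|^2\le2d\,\mathcal E(f). \tag{5.2}$$
Put $N'=N-C$, with $C$ so large that every unit cube meeting $N'\Omega$ has its corners in $A_N$. The function $e^{-t^2}$ is convex for $t\ge1$, so (5.1) gives $\int_{N'\Omega}e^{-\bar\psi^2}\le\sum p_x$. Consequently
$$H(A_N)\ge\frac{(N')^{d-2}}{2d\gamma}\,I\big(2d\gamma(N')^2\big).$$
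For $\Lambda=2d\gamma N^2$ we have $\Lambda/\log\Lambda\sim d\gamma N^2/\log N$. Thus Lemma 5.1 proves (1.5).

**Lemma 5.2.** *Let $T=(\log(8d\gamma N^2\log N))^{1/2}$. Uniformly for $x/N$ in compact subsets of $\Omega$,*
$$\psi(x)^2=T^2-v(x/N)+o(1).$$

**Proof.** Put $v_N=2T(T-\psi)$, so that $\psi^2=T^2-v_N+v_N^2/(4T^2)$. We show that $v_N(x)-v(x/N)\to0$. On $A_N$ the equation $-\Delta\psi=\gamma\psi e^{-\psi^2}$ becomes
$$2dN^2\Delta v_N=F_N(v_N),\qquad F_N(t)=\frac{T^2}{2\log N}\Big(1-\frac t{2T^2}\Big)e^{t-t^2/(4T^2)}.$$
The function $F_N$ is increasing on $(-\infty,T^2]$ and converges locally uniformly to $e^t$. Also $v_N\le2T^2$. By (5.1), $F_N(v_N)\ge ce^{v_N/2}$ at the points of $A_N$ where $v_N\ge0$.

First, $v_N$ is bounded above when $x/N$ stays in a compact subset of $\Omega$. Take a ball in $\Omega$ with center $z$ and radius $r\le1$, and put $\zeta(x)=r^2-|x/N-z|^2$. On $\{\zeta\ge N^{-1/2}\}$ compare $v_N$ with $b=C_1-12\log\zeta$. On the inner boundary of this set, $b\ge2T^2\ge v_N$. At a positive interior maximum of $v_N-b$ we would have
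$$ce^{C_1/2}\zeta^{-6}\le F_N(v_N)\le2dN^2\Delta b\le C\zeta^{-2}.$$
This is impossible if the constant $C_1$ is large, so $v_N\le b$.

Second, $v_N\to\infty$ uniformly on the inner boundary of $A_N$. Let $x$ maximize $\psi$ on that boundary. By convexity and the gambler's ruin estimate, a neighbor $y\notin A_N$ of $x$ has probability at least $c/N$ of never hitting $A_N$. Thus $\psi(y)\le(1-c/N)\psi(x)$.

From a neighbor $y\in A_N$, the inner boundary is reached in mean time at most $CN$, by comparison with a slab. Also $-\Delta\psi\le\gamma p_x\psi(x)$ on $\{\psi>\psi(x)\}$. Stopping the walk when it leaves this set gives $\psi(y)\le(1+CNp_x)\psi(x)$. Averaging over the neighbors of $x$, we get
$$\gamma p_x=-\Delta\psi(x)/\psi(x)\ge c/N-CNp_x.$$
Hence $p_x\ge cN^{-2}$. On the inner boundary this gives $v_N\ge T^2-\psi^2\ge\log\log N-C$.

Now let $v^\lambda(y)=v(y/\lambda)-2\log\lambda$, which solves the same equation as $v$ in $\lambda\Omega$. Fix $\varepsilon>0$ and $\lambda>1$. Suppose the minimum of $v_N-v^\lambda(\cdot/N)$ on $A_N$ is below $-\varepsilon$. By the second fact it is attained at an interior point, where
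$$e^{v^\lambda}-o(1)\le F_N(v_N)\le e^{v^\lambda-\varepsilon}+o(1).$$
This is impossible for large $N$.

For $\lambda<1$, suppose the maximum of $v_N-v^\lambda(\cdot/N)$ on $\mathbb Z^d\cap N\lambda\Omega$ exceeds $\varepsilon$. By the first fact it is attained with $x/N$ in a fixed compact subset of $\lambda\Omega$, and the reversed inequalities give a contradiction. Let $\varepsilon\to0$ and $\lambda\to1$. $\square$

By Lemma 5.2, $p_x$ has order $1/(N^2\log N)$ on the support of $f(\cdot/N)$. Apply Theorem 1.2 with $\theta_x=\pm N^{-2-\varepsilon_0}f(x/N)/p_x$. By (5.1) and Markov's inequality, for each $t>0$,
$$\mathbf P\Big(\Big|\sum_xf(x/N)\big(\gamma\xi(x)-\psi(x)^2\big)\Big|>tN^d\ \Big|\ \mathcal C_{A_N}\Big)\le2\exp\big(-tN^{d-2-\varepsilon_0}+C_fN^{d-2-2\varepsilon_0}\log N\big).$$
Together with Lemma 5.2, this proves (1.6). $\square$

## 6. Proof of Theorem 1.4

For the unit ball, $\kappa=d-2$. Put
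$$F(R)=\frac{(d-2)V_d}{2\gamma}R^{d-2}\Big(2\log R-\log\log R+2+\log\frac{d\gamma}{(d-2)^2}\Big).$$
By Theorem 1.1 and Section 5, both $P_R:=\mathbf P(\mathcal C_{B(0,R)})$ and $\sup_y\mathbf P_y(\mathcal C_{B(0,R)})$ equal $\exp(-F(R)+o(R^{d-2}))$.

**Lemma 6.1.** *There is a constant $C_2$ such that, for large $R$, the walk covers $B(0,R)$ within $R^{C_2}$ steps with probability at least $P_R/2$.*

**Proof.** Let $Q=[-R,R]^d\cap\mathbb Z^d$. The mean number of visits to $Q$ is at most $CR^2$ from any starting point. So the probability of more than $R^{d+1}$ visits is at most $2\exp(-cR^{d-1})=o(P_R)$.

Condition on the sequence of successive positions in $Q$, which determines whether the ball is covered. Two successive positions $x,y$ can be more than one time unit apart only if both lie on the inner boundary of $Q$. Such a transition has probability at least $R^{-C}$. Indeed, outer neighbors of $x$ and $y$ are joined outside $Q$ by a Harnack chain of $O(\log R)$ balls.

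Since $\mathbf P_x(S_k=y)\le Ck^{-d/2}$, the conditional probability that this transition takes more than $t$ steps is at most $CR^Ct^{-1/2}$. Take $t$ to be a large power of $R$, and sum over the at most $R^{d+1}$ transitions. $\square$

Fix $\varepsilon>0$. For large $n$, let $R_n^\pm$ be the large solution of
$$F(R)\mp\varepsilon R^{d-2}=\log n.$$
Both sequences increase, and $(R_n^\pm)^{d-2}$ has order $\log n/\log\log n$.

Let $R=R_n^+$. Sum over the time at which a covered ball is first entered, and over its position relative to the walk at that time. For large $n$ this gives
$$\mathbf P(\rho_{2n}>R)\le CnR^d\exp\big(-F(R)+o(R^{d-2})\big)\le\exp(-\varepsilon R^{d-2}/2).$$
This is summable along $n=2^k$. By the Borel–Cantelli lemma and monotonicity, almost surely $\rho_n\le R_n^+$ for all large $n$.

Let $R=R_n^-$. Apply Lemma 6.1 in disjoint time intervals, each time to the ball centered at the current position. These trials are independent, so
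$$\mathbf P(\rho_n<R)\le\exp(-cnR^{-C_2}P_R)\le\exp\big(-e^{\varepsilon R^{d-2}/2}\big).$$
This is summable in $n$. Hence almost surely $\rho_n\ge R_n^-$ for all large $n$.

As $\varepsilon$ is arbitrary, almost surely
$$\log n=F(\rho_n)+o(\rho_n^{d-2}). \tag{6.1}$$
This gives the first assertion of the theorem, and therefore
$$(d-2)\log\rho_n=\log\log n-\log\log\log n+\log(\gamma/V_d)+o(1),$$
$$\log\log\rho_n=\log\log\log n-\log(d-2)+o(1).$$
Substituting these into (6.1) gives (1.7). $\square$

## 7. Proof of Theorem 1.5

Take $n$ points in a ball of radius $(1+o(1))(n/V_d)^{1/d}$ about the origin. Theorem 1.3 then gives the required lower bound on the probability.

For the upper bound let $|A|=n$. If $H(A)>n^{1-2/d}\log^2n$, the bound $-\log\mathbf P(\mathcal C_A)\ge cH(A)$ suffices. Otherwise, all but $o(n)$ points of $A$ have $p_x\le n^{-2/d}\log^3n$. At these points $\varphi\ge T$, for a number $T$ with $T^2\sim\frac2{d\gamma}\log n$.

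Fix $\varepsilon\in(0,1)$ and put
$$f=(\varphi-\varepsilon T)_+,\qquad s=p\,1\{\varphi>\varepsilon T\}.$$
Then $s$ is admissible, $\max s\to0$, and
$$\operatorname{Ent}(s)\ge\sum_x\mu(x)f(x)=\mathcal E(\varphi,f)\ge\mathcal E(f).$$
The function $f$ changes by more than $1$ along at most $2dH(A)=o(n)$ edges. So $\bar f\ge(1-\varepsilon)T-d$ on at least $n-o(n)$ unit cubes.

The isocapacitary inequality (see [13]) states that, for $t>0$,
$$\int|\nabla\bar f|^2\ge d(d-2)V_d^{2/d}\,t^2\,\operatorname{vol}\{\bar f\ge t\}^{1-2/d}.$$
Together with (5.2) it gives, uniformly in $A$,
$$\operatorname{Ent}(s)\ge\big((1-\varepsilon)^2-o(1)\big)\frac{(d-2)V_d^{2/d}}{d\gamma}\,n^{1-2/d}\log n.$$
Since $\max s\to0$, Lemma 3.1 with $\theta=0$ yields $-\log\mathbf P(\mathcal C_A)\ge(1-o(1))\operatorname{Ent}(s)$. Letting $\varepsilon\to0$ completes the proof. $\square$
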